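\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\allowdisplaybreaks

\title[Large-data regularity of the screened VPB system]{Global Regularity of the Vlasov-Poisson-Boltzmann System with Self-Consistent Screening for Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-species Vlasov-Poisson-Boltzmann system in $\R^3$ with Coulomb collisions, or very soft power-law collisions, screened at a length determined by the local density and the relative speed. We prove that every nonnegative Schwartz perturbation of the vacuum or of the Maxwellian launches a unique global smooth solution. There is no assumption of smallness or symmetry. The statistics are classical, so no pointwise bound is built into the equation, and the collision frequency is not bounded a priori. The proof shows that characteristics of the electric field focus only on a small set of velocities, and that an increase of the maximum by collisions would require a much larger set.
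\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Global smooth solutions of the Vlasov-Poisson-Boltzmann (VPB) system in three dimensions are known in perturbative regimes. For soft potentials without angular cutoff, Duan-Liu \cite{DL} constructed them near a Maxwellian, and Deng \cite{Deng} proved that they are smooth for positive times. The main question left by this theory is whether regularity persists when the data are large.

In a plasma the Coulomb force is divided into a mean field and binary collisions at the screening length, and this length shrinks as the density grows. The mathematical literature usually freezes the screening length or sends it to infinity. Here we keep its dependence on the solution, and we prove global regularity for data of any size.

\subsection{Equations}
For $t\ge0$ and $x,v\in\R^3$, the densities $F_\pm(t,x,v)\ge0$ of the two species solve
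\begin{equation}\label{vpb}
\begin{gathered}
\pa_tF_\pm+v\cdot\na_xF_\pm\pm E\cdot\na_vF_\pm=Q(F,F_\pm),\qquad F=F_++F_-,\\
\na_x\times E=0,\qquad \na_x\cdot E=\int_{\R^3}(F_+-F_-)\,dv,\qquad F_\pm|_{t=0}=F_{\pm,0},
\end{gathered}
\end{equation}
with $E(t)\in L^2_x$. The collision operator is
\[
Q(g,f)(v)=\int_{\R^3}\int_{\Sp}B\,\big(g(v_*')f(v')-g(v_*)f(v)\big)\,d\sigma dv_*,
\]
where $v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma$ and $v_*'=v+v_*-v'$.

\subsection{Collision Kernel}
Let $\rho(t,x)=\int F\,dv$ be the total density. We take
\begin{equation}\label{kernel}
B=\frac{|v-v_*|}{4\big(|v'-v|^2+\kappa^2\big)^{1+s}},\qquad
\kappa^2=1+\frac{\rho(t,x)}{1+|v-v_*|^2},\qquad \frac23\le s\le1 .
\end{equation}
Here $|v'-v|=|v-v_*|\sin(\theta/2)$, where $\theta\in[0,\pi]$ is the deflection angle. The kernel has the usual collisional symmetries. Hence the conservation laws and the $H$-theorem hold, and Maxwellians are equilibria.

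For $s=1$, \eqref{kernel} is the Born cross section of the screened Coulomb potential $e^{-\kappa|x|}/|x|$. The screening length $\kappa^{-1}$ behaves like $|v-v_*|/\sqrt\rho$. For a thermal pair at temperature $\Theta$ this is the Debye length $\sqrt{\Theta/\rho}$, and for a fast pair it is Bohr's adiabatic length; see \cite{LP,ZTR}. The two constants $1$ in $\kappa^2$ keep this length finite in vacuum and positive at $v=v_*$. They, and the physical constants that we have normalized, may be given any positive values. For $s<1$, setting $\kappa=0$ gives $B\approx|v-v_*|^{\gamma}\theta^{-2-2s}$ with $\gamma=-1-2s$, which is one of the soft potentials treated in \cite{Deng}.

Screening does not make $Q$ a bounded perturbation of the Vlasov-Poisson system. For instance, if $s=1$ and $F$ is a Maxwellian with $\rho=\Theta^2\gg1$, then collisions with a large deflection occur at the rate $\rho^{1/4}$.

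We recall the related results. The near-Maxwellian theory of the VPB system starts with Guo \cite{Guo}; see \cite{DL,Deng,CDL} for non-cutoff kernels and \cite{JWX} for data of small relative entropy. For general large data there are renormalized solutions \cite{Lions}, whose regularity and uniqueness are unknown. Without collisions, large-data regularity is due to Pfaffelmoser \cite{Pf} and Lions-Perthame \cite{LPe}. It was extended to linear Fokker-Planck collisions by Bouchut \cite{Bou} and to semiconductor collisions by Andr\'easson \cite{And}. For binary collisions without a field, Imbert-Silvestre \cite{IS} proved regularity conditional on macroscopic bounds, and Zhu \cite{Zhu} obtained unconditional bounds for hard spheres in one space dimension. For very hard potentials, singularities can form \cite{BCG}.

The closest three-dimensional result is that of Golding-Henderson \cite{GH}, who proved large-data regularity for the Landau-Fermi-Dirac equation. That equation has no field, and the Pauli principle supplies an $L^\infty$ bound from the start. In \eqref{vpb} this bound has to be proved. As far as we know, Theorem \ref{main} is the first large-data regularity theorem in three dimensions for a VPB system with local binary collisions and classical statistics.

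\subsection{Reformulation}
Put $u=v'-v$ and $w=v_*'-v$. Then $u\cdot w=0$ and $v_*=v+u+w$. For $r,y\ge0$ define
\[
\kappa(y)^2=1+\frac{\rho}{1+y^2},\qquad k(r,y)=\big(r^2+\kappa(y)^2\big)^{-1-s},
\]
and write $k$ for $k(|u|,|u+w|)$. The Carleman representation of $Q$ is $Q=Q^+-Q^-$, with $Q^-(g,f)=\nu(g)f$ and
\begin{align}
Q^+(g,f)(v)&=\iint\delta(u\cdot w)\,k\,g(v+w)f(v+u)\,dudw,\label{gain}\\
\nu(g)(v)&=\int g(v+y)\,\frac{2\pi}{|y|}\int_0^{|y|}k(r,|y|)\,r\,dr\,dy.\label{loss}
\end{align}
The measure $\delta(u\cdot w)\,dudw$ is $|w|^{-1}dw$ times the area measure on the plane $u\perp w$. The same holds with $u$ and $w$ exchanged. In all these expressions $\rho$ is a parameter, so that $Q$ is bilinear in $(g,f)$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The state at spatial infinity is $M=0$ or $M=\mu$. Set $G_\pm=F_\pm-M$ and $G=G_++G_-$. Since $Q(M,M)=0$,
\begin{equation}\label{eqG}
\pa_tG_\pm+v\cdot\na_xG_\pm\pm E\cdot\na_vG_\pm+\nu(F)G_\pm=\mp E\cdot\na_vM+Q^+(F,G_\pm)+Q(G,M).
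\end{equation}

\subsection{Notations}
We write $\<v\>=(1+|v|^2)^{1/2}$, and $a\lesssim b$ means $a\le Cb$. The Lebesgue measure of $W$ is $|W|$. For functions of $v$,
\[
|g|_N=\sup_v\<v\>^N|g(v)|,\qquad |g|_*=\|\<v\>^{8/3}g\|_{L^2_v}.
\]
We also use
\[
q=\int(F_+-F_-)\,dv,\qquad J=\int v(F_+-F_-)\,dv,\qquad \varrho=\sum_\pm\int|G_\pm|\,dv .
\]
Note that $|q|\le\varrho$, $\rho\le2+\varrho$ and $\varrho\le2+\rho$.

A solution is \emph{smooth on $[0,T]$} if the following conditions hold:
\begin{itemize}
\item $F_\pm\ge0$, and $F_\pm$ is $C^1$ in $t$;
\item $\<v\>^N\pa_{x,v}^\alpha F_\pm$ is bounded and continuous on $[0,T]\times\R^6$ for all $N$ and $\alpha$;
\item $\<v\>^{8/3}G_\pm\in C([0,T];L^2_{x,v})$ and $E\in C([0,T];L^2_x)$.
\end{itemize}
These conditions imply that, for every $N$,
\begin{equation}\label{vanish}
\<v\>^NG_\pm(t,x,v)\to0\quad\text{as }|x|+|v|\to\infty,\text{ uniformly in }t\in[0,T].
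\end{equation}

\subsection{Main results}

\begin{Thm}\label{main}
Let $B$ be given by \eqref{kernel} with $\frac23\le s\le1$, and let $M=0$ or $M=\mu$. Assume that $F_{\pm,0}\ge0$ and $F_{\pm,0}-M\in\mathscr S(\R^3_x\times\R^3_v)$. Then \eqref{vpb} has a unique solution that is smooth on $[0,T]$ for every $T<\infty$. In particular, for all $N$, $\alpha$ and $T$,
\[
\sup_{0\le t\le T}\Big(\sum_\pm\|\<v\>^N\pa^\alpha_{x,v}F_\pm(t)\|_{L^\infty_{x,v}}+\|\pa_x^\alpha E(t)\|_{L^\infty_x}\Big)<\infty .
\]
\end{Thm}

The data may contain vacuum regions and may carry a net charge. The theorem does not settle the large-data problem for the unscreened kernels of \cite{Deng}, or for a frozen screening length. Also, the kernel \eqref{kernel} is integrable in $\sigma$, so regularity is propagated and not created. We make no claim about bounds that are uniform in time.

We now describe the proof. Let $A$ be the maximum of $F_\pm$ up to time $t$. There are three steps.

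First, the energy controls $\na_xE$ in $L^2+L^{5/3}$. Since $\frac53>\frac32$, this is enough to show that the backward characteristics from any point $(t,x)$ spread like straight lines, except for a set of velocities of measure $O(A^{2/3})$. The argument uses the maximal function inequality in the manner of Crippa-De Lellis \cite{CdL}. The threshold $\frac32$ is the one that appears in volume comparison under integral curvature bounds \cite{PW}. Screening keeps the collision frequency below the plasma frequency $\sqrt\rho$, so the collision term can be integrated along these characteristics. The result is the pointwise estimate
\begin{equation}\label{key}
\int_WF(t,x,v)\,dv\lesssim A^{6/5}|W|^{7/10}\qquad\text{for every }W\subset\R^3 .
\end{equation}

Second, we examine $Q$ at a maximum point, as Silvestre \cite{Sil} did for non-cutoff kernels. We use the cancellation lemma of \cite{ADVW} and an elementary form of the smoothing property of the gain term found by Lions \cite{Lions}. Collisions at relative speed $V$ can raise the maximum only if the average of $F$ on a ball of radius about $V$ is close to $A$, up to logarithms. By \eqref{key} this forces $V\le A^{1/4}$. Such a ball is so dense that its collisions are screened out. This bounds $A$.

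Third, we propagate decay in $v$ with a polynomial barrier, as in \cite{GHS,GH}. Here \eqref{key} controls both the density and the field.

Section \ref{sec2} contains the estimates on $Q$, the local theory and the energy inequality. Section \ref{sec3} contains the three steps above and the proof of Theorem \ref{main}.

\section{Preliminaries}\label{sec2}

We begin with the effect of screening on the size of $Q$.

\begin{Lem}\label{Lfreq}
For $f,g\ge0$ we have $\nu(g)\lesssim(1+\rho)^{-1/2}\|g\|_{L^1}$ and
\begin{gather}
Q^+(g,f)\lesssim(1+\rho)^{-1/2}\big(\|g\|_{L^1}\|f\|_{L^\infty}+\|g\|_{L^\infty}\|f\|_{L^1}\big),\label{freq}\\
Q^+(g,M)+Q^+(M,g)\lesssim\|g\|_{L^\infty}^{1/3}\|g\|_{L^1}^{2/3}.\label{freqM}
\end{gather}
\end{Lem}

\begin{proof}
Since $\kappa\ge1$ and $2s\ge1$,
\[
\frac1y\int_0^yk(r,y)\,r\,dr\lesssim\min\Big\{\frac{y}{\kappa(y)^{2+2s}},\frac1{y\kappa(y)^{2s}}\Big\}\lesssim\frac1{\<y\>\kappa(y)}\le(1+\rho)^{-1/2}.
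\]
This bounds $\nu(g)$. On $\{|u|\le|w|\}$ we have $k\lesssim k(|u|,|w|)$, and we integrate first in $u$. On $\{|w|\le|u|\}$ we have $k\lesssim k(|w|,|u|)$, and we integrate first in $w$. This gives \eqref{freq}. Finally, $k\le1$ and the integral of $M$ over any plane is at most $1$. So the left side of \eqref{freqM} is at most $2\int g(v+y)|y|^{-1}dy$, and \eqref{freqM} follows.
\end{proof}

The next lemma is a form of the cancellation lemma of \cite{ADVW}. For $0<\ve\le1$, let $Q_\ve$ be the part of $Q$ with $|u|\le\ve|w|$.

\begin{Lem}\label{Lcancel}
We have
\begin{equation}\label{cancel}
Q(g,f)(v)=\iint\delta(u\cdot w)\,k\,g(v+w)\big(f(v+u)-f(v)\big)\,dudw+f(v)\int g(v+w)S(|w|)\,dw .
\end{equation}
The same formula holds for $Q_\ve$, with $k$ replaced by $k\1_{|u|\le\ve|w|}$ and $S$ replaced by a function $S_\ve$. Moreover,
\begin{equation}\label{Sbound}
S_\ve(y)\le C\ve^4y\,k(\ve y,y)\log(2+y),\qquad S(y)\le C\,\frac{\log(2+y)}{y\<y\>^{2s}} .
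\end{equation}
\end{Lem}

\begin{proof}
Let $r_\ve=\ve y/\sqrt{1+\ve^2}$. If $|u+w|=y$, then $|u|\le\ve|w|$ means $|u|\le r_\ve$. So \eqref{gain} and \eqref{loss} give the formula for $Q_\ve$ with
\[
S_\ve(y)=\frac{2\pi}y\Big(\int_0^{\ve y}k\big(r,\sqrt{y^2+r^2}\big)\,r\,dr-\int_0^{r_\ve}k(r,y)\,r\,dr\Big).
\]
For $S$ the two upper limits are $\infty$ and $y$.

Since $\kappa(\sqrt{y^2+r^2})^2\ge\kappa(y)^2/(1+r^2/y^2)$, for $r\le y$ we have
\[
k\big(r,\sqrt{y^2+r^2}\big)\le(1+3r^2/y^2)\,k(r,y).
\]
Hence
\[
S_\ve(y)\le\frac{6\pi}{y^3}\int_0^{\ve y}k(r,y)\,r^3dr+\frac{2\pi}y\int_{r_\ve}^{\ve y}k(r,y)\,r\,dr .
\]
For the first term, note that $\int_0^ak(r,y)r^3dr\lesssim a^4k(a,y)\log(2+a)$, as one sees by treating $a\le\kappa(y)$ and $a\ge\kappa(y)$ separately. For the second, use $r_\ve\ge\ve y/\sqrt2$ and $\ve^2y^2-r_\ve^2\le\ve^4y^2$. This proves the first bound in \eqref{Sbound}. The second follows from
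\[
S(y)\le S_1(y)+\frac{2\pi}y\int_y^\infty\<r\>^{-2-2s}\,r\,dr .\qedhere
\]
\end{proof}

The following estimate on the sphere gains a power of the $L^1$ norm.

\begin{Lem}\label{Lsphere}
If $0\le a\le b$ on $\Sp$, where $b$ is a constant, then
\[
\iint_{\Sp\times\Sp}\delta(\omega\cdot\omega')\,a(\omega)a(\omega')\,d\omega d\omega'\lesssim b^{3/4}\|a\|_{L^1}^{5/4}.
\]
\end{Lem}

\begin{proof}
Let $\mathcal Ra(\omega)=\int\delta(\omega\cdot\omega')a(\omega')\,d\omega'$. Two distinct great circles meet at two points, and this gives
\[
\|\mathcal Ra\|_{L^2}^2=2\iint\frac{a(\omega')a(\omega'')}{|\omega'\times\omega''|}\,d\omega'd\omega''\lesssim b^{1/2}\|a\|_{L^1}^{3/2}.
\]
In the last step we split the $\omega''$ integral at $|\omega'\times\omega''|=(\|a\|_{L^1}/b)^{1/2}$. Now use the Cauchy-Schwarz inequality and $\|a\|_{L^2}^2\le b\|a\|_{L^1}$.
\end{proof}

For the local theory we need bounds that are linear in the top norm.

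\begin{Lem}\label{Ltame}
Replace $k$ in $Q^\pm$ by any kernel bounded by $C\<u\>^{-2-2s}$, such as $\pa_\rho^jk$ with $j\ge0$. Then, for $N\ge4$,
\begin{gather}
|Q^\pm(g,f)|_N\lesssim|g|_4|f|_N+|g|_N|f|_4,\label{tame}\\
|Q^\pm(g,f)|_*+|Q^\pm(f,g)|_*\lesssim|g|_8|f|_*.\label{tame2}
\end{gather}
\end{Lem}

\begin{proof}
The bounds for $Q^-$ follow from $|\nu(g)|\lesssim\|g\|_{L^1}$. For $Q^+$ we use $|v|^2\le|v+u|^2+|v+w|^2$.

On the set $\<v+u\>\ge\<v\>/2$ we integrate first in $u$ and get
\[
C\<v\>^{-N}|f|_N\int|g(v+w)||w|^{-1}dw .
\]
On the complement, $|u|\ge\<v\>/2$ and $\<v+w\>\ge\<v\>/2$. There we integrate first in $w$ and get $C\<v\>^{2-N}|g|_N\<v\>^{-3-2s}\|f\|_{L^1}$. This proves \eqref{tame}.

The map $f\mapsto Q^+(\<\cdot\>^{8/3}|g|,f)$ is bounded by $C|g|_8$ on $L^1$ and on $L^\infty$, hence on $L^2$. Since $\<v\>\le\<v+u\>\<v+w\>$, this bounds $|Q^+(g,f)|_*$. Finally, $\<u\>^{-10/3}\<v+u\>^{-8}\lesssim\<v\>^{-10/3}\<v+u\>^{-14/3}$, so
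\[
|Q^+(f,g)(v)|\lesssim|g|_8\<v\>^{-10/3}\int\frac{|f(v+w)|}{|w|}\,dw\lesssim|g|_8\<v\>^{-13/3}|f|_* .
\]
As $\<v\>^{8/3-13/3}\in L^2$, \eqref{tame2} follows.
\end{proof}

Let $\chi$ be a smooth radial function of integral $1$ supported in the unit ball. By Newton's theorem,
\begin{equation}\label{split}
E=\chi*E+K*q,\qquad|K(x)|\lesssim|x|^{-2}\1_{|x|\le1}.
\end{equation}
Therefore $\|\pa^\alpha E\|_{L^\infty}\lesssim\|E\|_{L^2}+\|\pa^\alpha q\|_{L^\infty}$. Since $|\na K|\lesssim|x|^{-3}$, we also have the usual logarithmic estimate
\begin{equation}\label{log}
\|\na E\|_{L^\infty}\lesssim1+\|E\|_{L^2}+\|q\|_{L^\infty}\log\big(e+\|\na q\|_{L^\infty}\big).
\end{equation}
The continuity equation $\pa_tq+\na_x\cdot J=0$ gives
\begin{equation}\label{ampere}
\pa_tE=-\na\Delta^{-1}\na\cdot J,\qquad\frac12\frac{d}{dt}\|E\|_{L^2}^2=-\int E\cdot J\,dx,
\end{equation}
where $\|J\|_{L^2}\lesssim\sum_\pm\|\<v\>^{8/3}G_\pm\|_{L^2}$.

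\begin{Lem}\label{Llocal}
Under the assumptions of Theorem \ref{main}, there are $T_*\in(0,\infty]$ and a unique solution that is smooth on $[0,T]$ for all $T<T_*$. If $T_*<\infty$, then $\|E(t)\|_{L^2}+\sup_x|F(t,x)|_8$ is unbounded on $[0,T_*)$.
\end{Lem}

\begin{proof}
For the construction, replace $\rho$ in the kernel by a smooth function of $\rho$ with bounded derivatives, which equals $\rho$ for $\rho\ge0$ and is at least $-\frac12$. Start from the initial data. Given $(F^j_\pm,E^j)$, let $F_\pm^{j+1}$ solve the linear transport equation with field $E^j$ and source $Q(F^j,F^j_\pm)$, the kernel being computed from $F^j$. Define $E^{j+1}$ by the first equation in \eqref{ampere}. The source has zero integral in $v$, so $\na\cdot E^{j+1}=q^{j+1}$. Consider the norm
\[
\mathcal N=\|E\|_{L^2}+\sum_\pm\Big(\|\<v\>^{8/3}G_\pm\|_{L^2}+\sum_{|\alpha|\le1}\sup_x|\pa^\alpha_{x,v}F_\pm|_8\Big).
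\]

Derivatives in $v$ act on $Q$ by the Leibniz rule. Derivatives in $x$ may also fall on the kernel, and then they produce $\pa_\rho^jk$ and derivatives of $\rho$. We integrate along characteristics for the sup norms, and use the $L^2$ energy identity for $G_\pm$. Lemma \ref{Ltame} and \eqref{split} give
\[
\mathcal N^{j+1}(t)\le\mathcal N(0)+\int_0^t\Psi(\mathcal N^j)(1+\mathcal N^{j+1})\,d\tau
\]
with an increasing function $\Psi$. So the iterates are bounded on a time interval that depends only on $\mathcal N(0)$. Differences of iterates, or of two solutions, satisfy a linear inequality in the norm obtained from $\mathcal N$ by omitting $|\alpha|=1$. This gives convergence and uniqueness.

By \eqref{tame} and \eqref{split}, the inequality for any higher weight or derivative is linear once the lower norms are bounded. Hence the limit is smooth on the same interval. By \eqref{tame}, the quantity $n(t)=\sum_\pm\sup_x|\min\{F_\pm,0\}|_8$ satisfies $n(t)\lesssim\int_0^tn$. So $F_\pm\ge0$, and the kernel is the original one.

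Suppose that $T_*<\infty$ and that $\|E\|_{L^2}+\sup_x|F|_8$ stays bounded. Then $E$ is bounded, and $\|\<v\>^{8/3}G_\pm\|_{L^2}$ is bounded by \eqref{eqG} and \eqref{tame2}. By \eqref{log} and \eqref{tame}, the quantity $Y=e+\sum_\pm\sup_x|\na_{x,v}F_\pm|_8$ satisfies $Y(t)\le Y(0)+C\int_0^tY\log Y$. Thus $\mathcal N$ stays bounded and the solution extends beyond $T_*$.
\end{proof}

The last lemma of this section contains all that we need from the conservation laws.

\begin{Lem}\label{Lenergy}
For $t<T_*$ we have $\|E(t)\|_{L^2}\lesssim1$. If $F_\pm(t)\le A$ with $A\ge1$, then $\varrho(t)\le\varrho_1+\varrho_2$, where $\varrho_1\ge0$, $0\le\varrho_2\le\rho$ and
\begin{equation}\label{rho12}
\|\varrho_1\|_{L^2}+\|\varrho_1\|_{L^\infty}\lesssim1,\qquad\|\varrho_2\|_{L^{5/3}}\lesssim A^{2/5}.
\end{equation}
The constants depend only on the initial data.
\end{Lem}

\begin{proof}
Define
\[
h_\pm=\begin{cases}\frac12\<v\>^2F_\pm&\text{if }M=0,\\ F_\pm\log(F_\pm/\mu)-F_\pm+\mu&\text{if }M=\mu,\end{cases}
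\qquad\eta=\sum_\pm\int h_\pm\,dv .
\]
Then $h_\pm\ge0$, and $h_\pm(0)\lesssim\<v\>^2|G_\pm(0)|$ is integrable. The conservation laws and the $H$-theorem give
\[
\pa_t\eta+\na_x\cdot\sum_\pm\int vh_\pm\,dv\le E\cdot J .
\]
To justify this when $M=\mu$ and $F_\pm$ vanishes somewhere, note that $F_\pm+\delta\mu$ solves the same equation, with the same field and kernel, up to an error $O(\delta\<v\>^{-N})$. The resulting error in the inequality is $O(\delta|\log\delta|)$.

On $[0,T]$ with $T<T_*$, the functions $h_\pm$ decay rapidly in $v$, uniformly in $x$. Hence $\int|v|h_\pm\,dv\le C_T\eta^{5/6}$. With $\zeta=\<x/R\>^{-4}$, H\"older's inequality gives
\[
\frac d{dt}\int\zeta\eta\,dx\le\int\zeta E\cdot J\,dx+C_TR^{-1/2}\Big(1+\int\zeta\eta\,dx\Big).
\]
Letting $R\to\infty$ and using \eqref{ampere}, we see that $\int\eta\,dx+\frac12\|E\|_{L^2}^2$ is bounded by its initial value.

If $M=0$, take $\varrho_1=0$ and $\varrho_2=\rho$. If $M=\mu$, let $\varrho_2=\sum_\pm\int F_\pm\1_{F_\pm>4\sqrt\mu}\,dv$, and let $\varrho_1$ be the contribution to $\varrho$ of the sets $\{F_\pm\le4\sqrt\mu\}$. On these sets
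\[
|G_\pm|\lesssim\mu^{1/4}|\sqrt{F_\pm}-\sqrt\mu|\le\mu^{1/4}h_\pm^{1/2},
\]
so $\varrho_1\lesssim\min\{1,\eta^{1/2}\}$. On their complements $h_\pm\gtrsim\<v\>^2F_\pm$. In both cases $\varrho_2\lesssim AL^3+L^{-2}\eta$ for all $L>0$, and so $\varrho_2^{5/3}\lesssim A^{2/3}\eta$.
\end{proof}

\section{Regularity}\label{sec3}

In this section $(F_\pm,E)$ is the solution given by Lemma \ref{Llocal}, and we suppose that $T_*<\infty$. Constants may depend on the initial data and on $T_*$, but not on $t<T_*$. Our goal is the following a priori estimate.

\begin{Thm}\label{apriori}
There is $C>0$ such that $\<v\>^{14}F_\pm\le C$ on $[0,T_*)\times\R^6$.
\end{Thm}

We first prove the dispersion estimate. Its constants are universal.

\begin{Lem}\label{Ldisp}
Let $\mathcal E:[0,t]\times\R^3\to\R^3$ be bounded and continuous. Suppose that
\begin{equation}\label{haj}
|\mathcal E(\tau,y)-\mathcal E(\tau,\tilde y)|\le|y-\tilde y|\big(g(\tau,y)+g(\tau,\tilde y)\big)
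\end{equation}
with a bounded Borel function $g\ge0$. Suppose also that for each $\tau$ we have $g(\tau)\le g_1+g_2$, where $\|g_1\|_{L^2}\le a_1$ and $\|g_2\|_{L^{5/3}}\le a_2$. Fix $x\in\R^3$, and let $X(\tau,v)$ solve
\[
\pa_\tau^2X=\mathcal E(\tau,X),\qquad X(0)=x,\qquad\pa_\tau X(0)=-v .
\]
Then there is a set $Z\subset\R^3$ with
\begin{equation}\label{Z}
|Z|\lesssim t\,a_1^2+t^{1/3}a_2^{5/3}
\end{equation}
such that, for $0<\tau\le t$, $1<p<\infty$ and measurable $W\subset\R^3\setminus Z$,
\begin{equation}\label{disp}
\int_W|H(X(\tau,v))|\,dv\lesssim\tau^{-3/p}|W|^{1-1/p}\|H\|_{L^p}.
\end{equation}
\end{Lem}

\begin{proof}
Define the decreasing family of sets
\[
U_\tau=\Big\{v:\int_0^\tau\tau'g\big(\tau',X(\tau',v)\big)\,d\tau'\le\frac18\Big\},\qquad Z=\R^3\setminus U_t .
\]
Let $v,\tilde v\in U_\tau$. Put $D(\tau')=X(\tau',v)-X(\tau',\tilde v)$ and $d=\sup_{0<\tau'\le\tau}|D(\tau')|/\tau'$, which is finite. Integrating the equation twice and using \eqref{haj}, we get
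\[
|D(\tau')+\tau'(v-\tilde v)|\le\tau'\int_0^{\tau'}|\pa_\tau^2D|\le\frac{\tau'd}4,\qquad0<\tau'\le\tau .
\]
Hence $d\le\frac43|v-\tilde v|$, and then $|D(\tau)|\ge\frac23\tau|v-\tilde v|$.

So $X(\tau,\cdot)$ is injective on $U_\tau$, and its inverse is Lipschitz with constant $3/(2\tau)$. It follows that
\[
\int_{U_\tau}|H(X(\tau,v))|^p\,dv\le\Big(\frac3{2\tau}\Big)^3\|H\|_{L^p}^p .
\]
By H\"older's inequality, \eqref{disp} holds for every $W\subset U_\tau$, and in particular for $W\subset U_t$.

If $v\in Z$, then $\int_0^t\tau g(\tau,X(\tau,v))\1_{U_\tau}(v)\,d\tau=\frac18$. Integrate this identity over a set $W\subset Z$ of finite measure, and apply \eqref{disp} on $W\cap U_\tau$ with $p=2$ and $p=\frac53$. This gives
\[
|W|\lesssim\int_0^t\Big(\tau^{-1/2}|W|^{1/2}a_1+\tau^{-4/5}|W|^{2/5}a_2\Big)d\tau\lesssim t^{1/2}|W|^{1/2}a_1+t^{1/5}|W|^{2/5}a_2 .
\]
Thus $|W|$ is bounded by the right side of \eqref{Z}, and so is $|Z|$.
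\end{proof}

We now apply this lemma to the collisional equation.

\begin{Lem}\label{Lspread}
Suppose that $F_\pm\le A$ on $[0,t]\times\R^6$, with $A\ge1$. Then, for every $x$ and every measurable $W\subset\R^3$,
\begin{equation}\label{spread}
\int_WF(t,x,v)\,dv\le C_0A^{6/5}|W|^{7/10},
\end{equation}
where $C_0$ is independent of $A$, $t$, $x$ and $W$.
\end{Lem}

\begin{proof}
For $t\le T_*/2$ the estimate follows from the smoothness of the solution on $[0,T_*/2]$. Let $t>T_*/2$ and fix a sign $\pm$.

\smallskip\noindent{\bf Step 1. The exceptional set.}
The backward characteristics from $(t,x)$ are those of Lemma \ref{Ldisp} with $\mathcal E(\tau)=\pm E(t-\tau)$. We use three standard facts. For a $C^1$ field, \eqref{haj} holds when $g$ is a constant times the Hardy-Littlewood maximal function of $|\na\mathcal E|$; see \cite{CdL}. For $1<p<\infty$, the maximal operator is bounded on $L^p$, and so is the map $q\mapsto\na E$; see \cite{Stein}.

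By Lemma \ref{Lenergy} we can write $q=q_1+q_2$ with $|q_i|\le\varrho_i$. So we may take $a_1\lesssim1$ and $a_2\lesssim A^{2/5}$, and then $|Z|\lesssim A^{2/3}$. Consequently
\begin{equation}\label{onZ}
\int_{W\cap Z}F_\pm\,dv\le A|Z|^{3/10}|W|^{7/10}\lesssim A^{6/5}|W|^{7/10}.
\end{equation}

\smallskip\noindent{\bf Step 2. The source term.}
We claim that the right side of \eqref{eqG} is bounded, uniformly in $v$, by a constant times
\[
H=|E|+A\min\{\varrho^{2/3},\varrho^{1/2}\}.
\]
Note that $|G_\pm|\le A$. If $\varrho\ge1$, then $1+\rho\approx\varrho$, and \eqref{freq} with the bound on $\nu$ gives $CA\varrho^{1/2}$ for the collision terms. If $\varrho\le1$, we write $F=2M+G$. We use \eqref{freqM} for the gain terms containing $M$, and the other two bounds of Lemma \ref{Lfreq} for the rest. This gives $CA\varrho^{2/3}$ and proves the claim.

Next, $\min\{\varrho^{20/9},\varrho^{5/3}\}\lesssim\varrho_1^2+\varrho_2^{5/3}$. Also $K\in L^r$ for $1\le r<\frac32$, so \eqref{split} and Young's inequality give
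\[
\|E\|_{L^{10/3}}\lesssim\|E\|_{L^2}+\|\varrho_1\|_{L^2}+\|\varrho_2\|_{L^{5/3}}.
\]
By Lemma \ref{Lenergy}, it follows that $\|H(\tau)\|_{L^{10/3}}\lesssim A^{6/5}$ for $\tau\le t$.

\smallskip\noindent{\bf Step 3. Integration along characteristics.}
Let $H_0(y)=\sup_v|G_\pm(0,y,v)|$. Since $\nu(F)\ge0$, equation \eqref{eqG} gives
\[
|G_\pm(t,x,v)|\le H_0(X(t,v))+C\int_0^tH\big(t-\tau,X(\tau,v)\big)\,d\tau .
\]
By \eqref{disp} with $p=\frac{10}3$,
\[
\int_{W\setminus Z}|G_\pm|\,dv\lesssim|W|^{7/10}\Big(t^{-9/10}\|H_0\|_{L^{10/3}}+A^{6/5}\int_0^t\tau^{-9/10}d\tau\Big)\lesssim A^{6/5}|W|^{7/10}.
\]
Together with \eqref{onZ} and $\int_WM\lesssim|W|^{7/10}$, this proves \eqref{spread}.
\end{proof}

The next lemma is an estimate at a fixed point $(t,x)$.

\begin{Lem}\label{Lmax}
There are constants $A_0$ and $C_1$, depending only on $C_0$ and $s$, with the following property. Let $A\ge A_0$, and let $f,F$ be functions of $v$ with $0\le f\le F\le2A$ and $f\le A$. Assume that $\rho=\int F\,dv$ and that $F$ satisfies \eqref{spread}. If $f(v)=A$, then
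\[
Q(F,f)(v)\le C_1A .
\]
\end{Lem}

\begin{proof}
Set $\ve=1/\log A$, which is small when $A_0$ is large. By \eqref{loss}, the loss term due to collisions with $|u|>\ve|w|$ equals $AL$, where
\[
L=\int F(v+w)\ell(|w|)\,dw,\qquad\ell(y)=\frac{2\pi}y\int_{r_\ve}^yk(r,y)\,r\,dr .
\]
Let $\lambda(y)=y\,k(y,y)$. Restricting the last integral to $[\ve y,2\ve y]$ or to $[y/2,y]$, we find
\begin{equation}\label{ell}
\ell(y)\gtrsim\ve^2y\,k(\ve y,y),\qquad\ell(y)\gtrsim\lambda(y).
\end{equation}
We show that all the other terms of $Q(F,f)(v)$ add up to at most $C\ve AL+CA$. This proves the lemma as soon as $C\ve\le1$.

\smallskip\noindent{\bf Step 1. Grazing collisions, $|u|\le\ve|w|$.}
Since $f$ attains its maximum at $v$, Lemma \ref{Lcancel} gives
\[
Q_\ve(F,f)(v)\le A\int F(v+w)S_\ve(|w|)\,dw .
\]
For $y\le A^6$, \eqref{Sbound} and \eqref{ell} give $S_\ve(y)\le C\ve^2\log(2+y)\ell(y)\le C\ve\ell(y)$. For $y>A^6$ we have $S_\ve(y)\le Cy^{-7/3}\log y$. By \eqref{spread}, this region contributes to the integral at most
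\[
C\sum_{V\ge A^6}A^{6/5}V^{\frac{21}{10}-\frac73}\log V\lesssim A^{-1/5}\log A\lesssim1 .
\]
Here and below $V$ runs over the powers of $2$. Thus $Q_\ve(F,f)(v)\le C\ve AL+CA$.

\smallskip\noindent{\bf Step 2. The gain from $|w|\le\ve|u|$.}
Here $k\lesssim k(|u|,|u|)$. We bound $F(v+w)$ by $2A$ and integrate first in $w$. By \eqref{ell}, this part of the gain is at most
\[
CA\ve^2\int f(v+u)\lambda(|u|)\,du\lesssim\ve^2AL .
\]

\smallskip\noindent{\bf Step 3. The gain from $\ve|w|<|u|<|w|/\ve$.}
Let $I_V$ be the part with $V\le|u+w|<2V$, for $V\in2^{\mathbb Z}$. There $u$ and $w$ both lie in the annulus
\[
\Omega_V=\{\ve V/2\le|w|\le2V\},
\]
and $k\lesssim\ve^{-4}k(V,V)$. Define
\[
m_V=\int_{\Omega_V}F(v+w)\,dw,\qquad\vartheta_V=\frac{m_V}{AV^3}\lesssim1,\qquad a(\omega)=\int_{\ve V/2}^{2V}F(v+r\omega)\,r\,dr .
\]
Then $a\lesssim AV^2$ and $\|a\|_{L^1(\Sp)}\lesssim m_V/(\ve V)$. We use $f\le F$ and write $u,w$ in polar coordinates. Lemma \ref{Lsphere} gives
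\begin{equation}\label{IV}
I_V\lesssim\ve^{-4}k(V,V)(AV^2)^{3/4}\Big(\frac{m_V}{\ve V}\Big)^{5/4}\lesssim\ve^{-6}A\,\lambda(V)\,m_V\,\vartheta_V^{1/4}.
\end{equation}

Consider first the scales with $\vartheta_V\le\ve^{52}$. On $\Omega_V$ we have $\lambda(|w|)\gtrsim\ve^5\lambda(V)$, and each $w$ lies in at most $C/\ve$ of the annuli. So \eqref{ell} yields
\[
\sum_V\lambda(V)m_V\lesssim\ve^{-6}L .
\]
By \eqref{IV}, these scales contribute at most $C\ve^{-12}\ve^{13}AL=C\ve AL$.

Now suppose that $\vartheta_V>\ve^{52}$. By \eqref{spread},
\[
\ve^{52}AV^3<m_V\lesssim A^{6/5}V^{21/10}.
\]
Hence $V\lesssim\ve^{-58}A^{2/9}$, and so $V\le A^{1/4}$ when $A_0$ is large. For these scales we use screening, through the inequality $\rho\ge m_V$. If $V\ge1$, then $\kappa(V)^2\ge m_V/(2V^2)$, and
\[
\lambda(V)m_V\lesssim V^{3+2s}m_V^{-s}\le\ve^{-52}V^{3-s}A^{-s}.
\]
The sum over $1\le V\le A^{1/4}$ is at most $C\ve^{-52}A^{(3-5s)/4}\le C\ve^{-52}A^{-1/12}$. If $V<1$, then $\kappa(V)^2\ge1+m_V/2$, and
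\[
\lambda(V)m_V\lesssim\frac{Vm_V}{(1+m_V)^{1+s}}\le Vm_V^{-1/6}\le\ve^{-52}V^{1/2}A^{-1/6},
\]
which is summable over $V<1$. By \eqref{IV}, the scales with $\vartheta_V>\ve^{52}$ contribute at most $C\ve^{-58}A^{11/12}\lesssim A$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
We use two barriers.

\smallskip\noindent{\bf Step 1. The $L^\infty$ bound.}
Choose $A_1\ge\max\{A_0,2\}$ with $F_{\pm,0}\le A_1/2$, and put $A(t)=A_1e^{(C_1+1)t}$. Suppose that $F_+$ or $F_-$ reaches $A(t)$ before time $T_*$. By \eqref{vanish}, there is a first contact $(t,x,v)$, with $t>0$. Let $f$ be the component that touches. At the contact point, $\na_xf=\na_vf=0$ and $\pa_tf\ge(C_1+1)A(t)$.

On the other hand, $F_\pm\le A(t)$ on $[0,t]$. So Lemmas \ref{Lspread} and \ref{Lmax} give $Q(F,f)\le C_1A(t)$ at that point. This contradicts \eqref{vpb}. Therefore $F_\pm\le\bar A:=A(T_*)$. From now on constants may depend on $\bar A$, and Lemma \ref{Lspread} reads
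\begin{equation}\label{spread2}
\int_WF(t,x,v)\,dv\lesssim|W|^{7/10}.
\end{equation}

\smallskip\noindent{\bf Step 2. The second barrier.}
Let
\[
P=P_0e^{\Lambda t},\qquad R(v)=(P^2+|v|^2)^{1/2},\qquad\Phi(t,v)=2^8\bar A\Big(\frac P{R(v)}\Big)^{14}.
\]
Then $\Phi\ge2\bar A$ for $|v|\le P$, and $\Phi\ge2\bar A(P/|v|)^{14}$ for $|v|\ge P$. Choose $P_0\ge2$ so large that $F_{\pm,0}$ and $M$ are at most $\Phi(0)/2$. The constant $\Lambda>0$ is chosen at the end, and no implicit constant depends on it.

Suppose that one component $f$ reaches $\Phi$ before time $T_*$. By \eqref{vanish} there is a first contact $(t,x,v)$. Since $f\le\bar A$, we must have $|v|\ge P$. Write $R=R(v)$ and $\Phi=\Phi(t,v)$. At the contact point,
\[
\pa_tf\ge\pa_t\Phi=14\Lambda\frac{|v|^2}{R^2}\Phi\ge7\Lambda\Phi,\qquad\na_xf=0,\qquad|\na_vf|\le\frac{14}P\Phi .
\]
Hence
\begin{equation}\label{contact}
7\Lambda\Phi\le\frac{14}P\|E(t)\|_{L^\infty}\Phi+Q(F,f)(v).
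\end{equation}

\smallskip\noindent{\bf Step 3. The density and the field.}
At time $t$ we have $F\le2\Phi$ everywhere. Put $P_1=P^{15/14}$. We use \eqref{spread2} for velocities of modulus at most $P_1$, and the barrier for the others. This gives
\begin{equation}\label{rhoP}
\|\rho(t)\|_{L^\infty}\lesssim P_1^{21/10}+P^{14}P_1^{-11}\lesssim P^{9/4}.
\end{equation}
By \eqref{split} and Lemma \ref{Lenergy},
\begin{equation}\label{EP}
\|E(t)\|_{L^\infty}\lesssim1+\|\varrho_2\|_{L^{5/3}}^{5/9}\|\varrho_2\|_{L^\infty}^{4/9}\lesssim P .
\end{equation}
A dyadic decomposition in $|w|$, together with \eqref{spread2} and \eqref{rhoP}, gives
\begin{equation}\label{potP}
\int\frac{F(v+w)}{|w|}\,dw\lesssim P_1^{11/10}+\frac{P^{9/4}}{P_1}\lesssim P^{33/28}.
\end{equation}

\smallskip\noindent{\bf Step 4. The collision term.}
We use \eqref{cancel} and the bound $k\le\<u\>^{-2-2s}$. By \eqref{Sbound} and \eqref{spread2}, the last term in \eqref{cancel} is at most
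\[
C\Phi\Big(1+\sum_{V\ge1}V^{\frac{21}{10}-1-2s}\log(2+V)\Big)\lesssim\Phi .
\]
We split the double integral in \eqref{cancel} into three regions.

\emph{(a) $|u|\le R/2$.} Here $R(v+u)\ge R/2$, so Taylor's formula gives
\[
f(v+u)-f(v)\le\Phi(v+u)-\Phi(v)\le u\cdot\na_v\Phi(v)+C\frac{|u|^2}{R^2}\Phi .
\]
On the plane $u\perp w$ the kernel is even in $u$, so the linear term integrates to zero. By \eqref{potP}, this region contributes at most
\[
C\Phi R^{-2s}\log(2+R)\,P^{33/28}\lesssim\Phi,
\]
because $R\ge P$ and $2s\ge\frac43>\frac{33}{28}$.

\emph{(b) $|u|>R/2$ and $R(v+u)\ge R/2$.} Here $f(v+u)\lesssim\Phi$. This region contributes at most $C\Phi R^{-2s}P^{33/28}\lesssim\Phi$.

\emph{(c) $|u|>R/2$ and $R(v+u)<R/2$.} Since $R(v+u)^2+R(v+w)^2\ge R^2$, we have $R(v+w)\ge R/2$. The integral of $F(v+w)\le2\Phi(v+w)$ over this part of the plane $w\perp u$ is at most $CR^2\Phi$. By \eqref{rhoP}, this region contributes at most
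\[
CR^2\Phi\int_{|u|>R/2}\frac{f(v+u)}{|u|^{3+2s}}\,du\lesssim\Phi\,P^{9/4}R^{-7/3}\lesssim\Phi .
\]

Altogether $Q(F,f)(v)\le C\Phi$. With \eqref{EP}, inequality \eqref{contact} becomes $7\Lambda\le C$, which is false if $\Lambda$ is large. For such a $\Lambda$ we therefore have $F_\pm<\Phi$ on $[0,T_*)$. Since $P\le P_0e^{\Lambda T_*}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{Llocal} gives a unique smooth solution on a maximal interval $[0,T_*)$. If $T_*$ were finite, Lemma \ref{Lenergy} and Theorem \ref{apriori} would bound $\|E(t)\|_{L^2}+\sup_x|F(t,x)|_8$ on $[0,T_*)$. This contradicts Lemma \ref{Llocal}. Hence $T_*=\infty$. The bounds on the derivatives of $E$ follow from \eqref{split}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, \emph{Entropy dissipation and long-range interactions}, Arch. Ration. Mech. Anal. 152 (2000), 327--355.

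\bibitem{And} H. Andr\'easson, \emph{Global existence of smooth solutions in three dimensions for the semiconductor Vlasov-Poisson-Boltzmann equation}, Nonlinear Anal. 28 (1997).

\bibitem{BCG} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

\bibitem{Bou} F. Bouchut, \emph{Existence and uniqueness of a global smooth solution for the Vlasov-Poisson-Fokker-Planck system in three dimensions}, J. Funct. Anal. 111 (1993), 239--258.

\bibitem{CDL} C. Cao, D. Deng and X. Li, \emph{The Vlasov-Poisson-Boltzmann/Landau system with polynomial perturbation near Maxwellian}, arXiv:2111.05569.

\bibitem{CdL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{Deng} D. Deng, \emph{Global regularity of the Vlasov-Poisson-Boltzmann system near Maxwellian without angular cutoff for soft potential}, arXiv preprint, December 2021.

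\bibitem{DL} R. Duan and S. Liu, \emph{The Vlasov-Poisson-Boltzmann system without angular cutoff}, Comm. Math. Phys. 324 (2013), 1--45.

\bibitem{GH} W. Golding and C. Henderson, \emph{Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation}, arXiv:2608.31071.

\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

\bibitem{Guo} Y. Guo, \emph{The Vlasov-Poisson-Boltzmann system near Maxwellians}, Comm. Pure Appl. Math. 55 (2002), 1104--1135.

\bibitem{IS} C. Imbert and L. Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022), 625--703.

\bibitem{JWX} Z. Jiang, Y. Wang and H. Xiong, \emph{Global well-posedness of Vlasov-Poisson-Boltzmann equations with neutral initial data and small relative entropy}, arXiv:2502.08516.

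\bibitem{LP} E. M. Lifshitz and L. P. Pitaevskii, \emph{Physical Kinetics}, Pergamon, Oxford, 1981.

\bibitem{Lions} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications, I, II, III}, J. Math. Kyoto Univ. 34 (1994).

\bibitem{LPe} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system}, Invent. Math. 105 (1991), 415--430.

\bibitem{PW} P. Petersen and G. Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. 7 (1997), 1031--1045.

\bibitem{Pf} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992), 281--303.

\bibitem{Sil} L. Silvestre, \emph{A new regularization mechanism for the Boltzmann equation without cut-off}, Comm. Math. Phys. 348 (2016), 69--100.

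\bibitem{Stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Zhu} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, arXiv:2612.02164.

\bibitem{ZTR} G. Zwicknagel, C. Toepffer and P.-G. Reinhard, \emph{Stopping of heavy ions in plasmas at strong coupling}, Phys. Rep. 309 (1999), 117--208.

\end{thebibliography}

\end{document}
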